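# Minimal Lagrangians of anti-de Sitter spacetimes in dimension 3+1, and a question of Bonsante and Seppi

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonsante and Seppi related equivariant spacelike surfaces in three-dimensional anti-de Sitter space to the Hamiltonian orbit of a minimal Lagrangian. We extend their theorem to dimension 3+1 by constructing the minimal Lagrangian for every globally hyperbolic maximal Cauchy-compact anti-de Sitter spacetime of that dimension. In every dimension we describe the orbit and bound the spectral distance on it by the oscillation of the Lagrangian angle. We answer negatively their question whether every Lagrangian in the orbit comes from a spacelike surface, and we determine exactly which area-preserving maps do.

## 1. Introduction

Let $n\ge2$ and let $\mathbb H^{n,1}=\{y\in\mathbb R^{n,2}:\langle y,y\rangle=-1\}$ be anti-de Sitter space. Let $M$ be a connected, globally hyperbolic, maximal, Cauchy-compact spacetime of dimension $n+1$ and curvature $-1$. The group $\Gamma=\pi_1M$ acts on $\mathbb H^{n,1}$ by holonomy. Cauchy hypersurfaces are always smooth and spacelike.

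The timelike geodesics of $\mathbb H^{n,1}$ form the Hermitian symmetric space
$$X=SO_0(n,2)/(SO(n)\times SO(2)).$$
It is $\mathbb H^2\times\mathbb H^2$ for $n=2$, and the Siegel upper half-space of genus two for $n=3$. The quotient $X_\Gamma=\Gamma\backslash X$ is a Kähler manifold.

The geodesics normal to a Cauchy hypersurface $\Sigma$ form a closed Lagrangian submanifold $\Lambda_\Sigma\subset X_\Gamma$, its *Gauss image*. If $\kappa_1,\dots,\kappa_n$ are the principal curvatures of $\Sigma$, put
$$\Theta_\Sigma=\sum_j\arctan\kappa_j .$$

Let $\mathcal L$ be the set of submanifolds of $X_\Gamma$ joined to a Gauss image by a smooth path of Lagrangian embeddings. For $L\in\mathcal L$, let $\widetilde L\subset X$ be its preimage and $\eta_L=\langle\vec H,J\,\cdot\rangle$ its mean curvature form. Here $\vec H$ is the trace of the second fundamental form. We call $L$:

- *integrable* if $\widetilde L$ has an equivariant lift to the future unit tangent bundle of the universal cover of $\mathbb H^{n,1}$, orthogonal to the geodesic flow;
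- *realizable* if the inclusion of $\widetilde L$ is the Gauss map of an equivariant spacelike embedding into $\mathbb H^{n,1}$.

### Previous results

For $n=2$, the spacetime $M$ corresponds to a pair of hyperbolic metrics $h_l,h_r$ on a closed oriented surface $S$ of genus at least two, with holonomy $\rho=(\rho_l,\rho_r)$, whenever its Cauchy surfaces are of that type [Me]. There is a unique minimal Lagrangian diffeomorphism $\varphi_{ML}:(S,h_l)\to(S,h_r)$ isotopic to the identity [La, Sc]. Its graph $\Lambda_{ML}$ is the Gauss image of the maximal surface [KS].

Bonsante and Seppi [BS] proved that the integrable Lagrangians form the Hamiltonian orbit of $\Lambda_{ML}$. They asked whether every element of the orbit is realizable [BS, §5]. Seppi [Se] reproved the Hamiltonian obstruction for graphs and remarked that the inverse construction will in general develop singularities. El Emam and Seppi [ES] proved an analogue of the orbit theorem for hypersurfaces of hyperbolic space with principal curvatures in $(-1,1)$.

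For $n\ge3$, Van der Veken and Wijffels [VW] developed the local theory. They showed that a Gauss map is minimal exactly when $\Theta_\Sigma$ is constant, and they gave the totally geodesic examples. Smoczyk [Sm] introduced the flow with speed $\Theta_\Sigma$ and proved a convergence theorem for $n=2$. To my knowledge, no general existence theorem for minimal Lagrangians in $X_\Gamma$ was known for any $n\ge3$, and the question of [BS] had not been answered.

### New results

**Theorem A.** *Let $n=3$. Then $M$ contains a Cauchy hypersurface with*
$$\arctan\kappa_1+\arctan\kappa_2+\arctan\kappa_3=0,\qquad |\kappa_j|\le\sqrt3 ,$$
*and the constant $\sqrt3$ is optimal. Its Gauss image $\Lambda_{ML}$ is the unique minimal Lagrangian in $\mathcal L$. Every Gauss image is Hamiltonian isotopic to $\Lambda_{ML}$, and*
$$\{L\in\mathcal L: L\text{ is integrable}\}=\mathrm{Ham}_c(X_\Gamma)\cdot\Lambda_{ML}.$$

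The holonomy need not be deformable to a Fuchsian one, and $\Gamma$ need not be Gromov hyperbolic.

Write $\gamma(L,\Lambda_\Sigma)$ for Viterbo's spectral distance (§4), and $\operatorname{osc}=\max-\min$.

**Theorem B.** *Let $n\ge2$.*

1. *All Gauss images lie in one orbit $\mathcal O$ of $\mathrm{Ham}_c(X_\Gamma)$. For $L\in\mathcal L$ the following are equivalent: $L\in\mathcal O$; $L$ is integrable; $\eta_L$ is exact.*
2. *If $L\in\mathcal O$ and $\eta_L=d\Theta_L$, then for every Cauchy hypersurface $\Sigma$,*
$$n\,\gamma(L,\Lambda_\Sigma)\le\operatorname{osc}\Theta_L+\operatorname{osc}\Theta_\Sigma .$$

**Theorem C.** *Let $n\ge2$.*

1. *Every realizable $L\in\mathcal O$ satisfies $\operatorname{osc}\Theta_L<n\pi$ and $\gamma(L,\Lambda_\Sigma)<2\pi$. If $\Lambda_\Sigma$ is minimal, then $\gamma(L,\Lambda_\Sigma)<\pi$. By contrast, $\gamma(\cdot,\Lambda_\Sigma)$ is unbounded on $\mathcal O$.*
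2. *Given $L\in\mathcal O$ and an open set meeting $L$, some Hamiltonian isotopy supported in that set takes $L$ to a non-realizable Lagrangian.*

**Theorem D.** *Let $n=2$ and let $h_l,h_r$ be arbitrary.*

1. *Let $\varphi:(S,h_l)\to(S,h_r)$ be an area-preserving diffeomorphism isotopic to the identity, with Beltrami coefficient $\mu$. Its graph in $S\times S$ is the Gauss image of a $\rho$-equivariant spacelike embedding if and only if its mean curvature form is exact, say $d\Theta$, and*
$$\max_S\big(\Theta+\arcsin|\mu|\big)-\min_S\big(\Theta-\arcsin|\mu|\big)<2\pi .$$
2. *Every open disc in $S$ supports a Hamiltonian diffeomorphism $\psi$ such that the graph of $\varphi_{ML}\circ\psi$ is not such a Gauss image. This graph is Hamiltonian isotopic to $\Lambda_{ML}$ in $S\times S$, so the question of [BS] has a negative answer for every $\rho$.*

In particular, a graph with exact mean curvature form is always realizable if $\operatorname{osc}\Theta\le\pi$, and never if $\operatorname{osc}\Theta\ge2\pi$.

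**Remarks on the formulation.** The theorem of [BS] is stated in $S\times S$. The $\mathbb R$-bundle used there is really defined over the infinite covering $X_\Gamma$ of $S\times S$, so we work in $X_\Gamma$. The proof in [BS] also chooses a path of Lagrangian embeddings ending at $\Lambda_{ML}$, and the hypothesis $L\in\mathcal L$ makes this explicit. By §2, removing that hypothesis amounts to the nearby Lagrangian conjecture for $\Sigma$, which we do not address. We also leave open the existence of $\Lambda_{ML}$ for $n\ge4$.

## 2. The space of timelike geodesics

View $X$ as the space of negative definite planes in $\mathbb R^{n,2}$. Let $U$ be the set of pairs $(y,v)$ with $y\in\mathbb H^{n,1}$ and $v$ a future unit timelike vector at $y$. The map $q(y,v)=\operatorname{span}(y,v)$ is a circle bundle $U\to X$. Its fibres are the orbits of the geodesic flow
$$\phi_t:\ y+iv\mapsto e^{-it}(y+iv).$$
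The form $\alpha=-\langle v,dy\rangle$ is a connection form. Being horizontal for $\alpha$ is the same as being orthogonal to the flow in the Sasaki metric.

Let $W=\operatorname{span}(y,v)^\perp$, and let $Z$ be the component of $d(y+iv)$ in $W\otimes\mathbb C$. Then $Z$ identifies $T_{q(y,v)}X$ unitarily with $W\otimes\mathbb C$. The Kähler form $\omega=\langle\cdot,J\cdot\rangle$ satisfies $q^*\omega=-d\alpha$. On horizontal vectors, $Z=d(y+iv)$.

Every unitary matrix is a product $O_1DO_2$ with $O_1,O_2$ real orthogonal and $D$ diagonal. So a Lagrangian plane in $T_{q(y,v)}X$ has an orthonormal basis $e_j$ with
$$Ze_j=e^{i\theta_j}w_j,$$
where $w_j$ is an orthonormal basis of $W$. We call the $\theta_j\in\mathbb R/\pi\mathbb Z$ its *angles* at $(y,v)$. The $e^{2i\theta_j}$ are the eigenvalues of $Z^TZ$, so the unordered angles vary continuously.

The next lemma is essentially contained in [VW].

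**Lemma 2.1.** *Let $(y,v)$ be a horizontal lift of a Lagrangian immersion, with angles $\theta_j$.*

(a) *The mean curvature form is $d\sum_j\theta_j$.*

(b) *The map $y_t=y\cos t+v\sin t$ is an immersion exactly where no $\theta_j$ equals $t+\pi/2$ modulo $\pi$. There it is spacelike, its Gauss map is the given immersion, and its principal curvatures are $\tan(\theta_j-t)$.*

*Proof.* (a) Along a horizontal lift, $(y,v)$ is a parallel frame of the tautological plane bundle $P$. Hence $Z$ identifies the Levi-Civita connection of $TX=\operatorname{Hom}(P,W)$ with the complexified metric connection of $W$. For any local orthonormal tangent frame $e_j$, we have $\sum\theta_j=\arg\det(Ze_1,\dots,Ze_n)$ modulo $\pi$. Its derivative in a direction $\xi$ is
$$\sum_j\langle\nabla_\xi e_j,Je_j\rangle=\langle\vec H,J\xi\rangle,$$
because $\langle \mathrm{II}(\cdot,\cdot),J\cdot\rangle$ is totally symmetric.

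(b) Write $y_t+iv_t=e^{-it}(y+iv)$. Then $dy_t(e_j)=\cos(\theta_j-t)w_j$ and $dv_t(e_j)=\sin(\theta_j-t)w_j$. ∎

Throughout, the shape operator is $B=\nabla\nu$, where $\nu$ is the future unit normal.

**Lemma 2.2** (cf. [Me, Lemma 6]). *A complete connected spacelike immersed hypersurface of $\mathbb H^{n,1}$ is embedded, is diffeomorphic to $\mathbb R^n$, and meets every timelike geodesic exactly once.*

*Proof.* Let $P$ be a negative definite plane. The orthogonal projection of the hypersurface to the Euclidean space $P^\perp$ does not decrease lengths of tangent vectors. By completeness it is a covering, hence a diffeomorphism. Exactly one point maps to $0$. ∎

Fix a Cauchy hypersurface $\Sigma$ and develop its universal cover $\widetilde\Sigma$ into $\mathbb H^{n,1}$. Identify its vectors with covectors. For $p\in T_x\widetilde\Sigma$ put $v_p=p+\sqrt{1+|p|^2}\,\nu(x)$, and define
$$\Psi:T^*\widetilde\Sigma\times\mathbb R\to U,\qquad \Psi(x,p,t)=\phi_t(x,v_p).$$
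Then $\Psi^*\alpha=dt-\lambda$, where $\lambda=\langle p,dx\rangle$ is the Liouville form.

By Lemma 2.2, the equivariant map $(x,p)\mapsto q(x,v_p)$ is bijective. It pulls $\omega$ back to $d\lambda$, so it is a diffeomorphism. Thus
$$(X_\Gamma,\omega)\cong(T^*\Sigma,d\lambda),\qquad \Lambda_\Sigma=\text{the zero section}.\tag{1}$$

The map $\Psi$ is the universal covering of $U$. Its domain is therefore the future unit tangent bundle of the universal cover of $\mathbb H^{n,1}$. We let $\Gamma$ act there through the holonomy of the lifted developing map of $M$. This is the "standard lift" of [BS]. It is independent of $\Sigma$, and it preserves the coordinate $t$. Consequently,
$$L\text{ is integrable}\iff\lambda|_L\text{ is exact}.\tag{2}$$

Write tangent vectors to $T^*\Sigma$ as $(\dot x,\dot p)$, with $\dot p$ the covariant derivative. At $(x,v_p)$, the orthogonal projection $W\to T_x\widetilde\Sigma$ is an isomorphism, since its kernel lies in the negative definite plane $\operatorname{span}(x,\nu)$. For $e\in T_x\widetilde\Sigma$,
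$$\langle Z(\dot x,\dot p),e\rangle=\langle\dot x,e\rangle+\langle \dot x,p\rangle\langle p,e\rangle+i\big\langle\dot p+\sqrt{1+|p|^2}\,B\dot x,\ e\big\rangle .$$
So the sum of the angles of a Lagrangian plane $\Pi$ at $(x,v_p)$ is
$$\vartheta(\Pi)=\arg\det\big((G\dot x+i\dot p)|_\Pi\big)\in\mathbb R/\pi\mathbb Z,\qquad G=1+p\otimes p+i\sqrt{1+|p|^2}\,B.\tag{3}$$
The determinant is computed in any real bases.

Local horizontal lifts of $L$ are given by $t=f$ with $df=\lambda|_L$. Passing to such a lift multiplies $Z$ by $e^{-if}$. Lemma 2.1(a) now gives
$$\eta_L=d\big(\vartheta(TL)\big)-n\,\lambda|_L .\tag{4}$$
On the zero section, $\vartheta\equiv\Theta_\Sigma$ modulo $\pi$, and so $\eta_{\Lambda_\Sigma}=d\Theta_\Sigma$.

## 3. Proof of Theorem B(1)

Suppose $\iota_s:\Sigma\to T^*\Sigma$ is a path of embeddings with every $\iota_s^*\lambda$ exact. Cartan's formula shows that $\iota_s^*\big(\omega(\partial_s\iota_s,\cdot)\big)$ is exact. Extending its primitives to compactly supported functions gives a Hamiltonian isotopy carrying $\iota_0(\Sigma)$ to $\iota_s(\Sigma)$.

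By Bernal and Sánchez [BeS], every Cauchy hypersurface is the zero set of a Cauchy temporal function. This is a smooth function with timelike gradient that increases from $-\infty$ to $+\infty$ along every inextendible future causal curve. Such functions form a convex set, so any two Cauchy hypersurfaces are joined by a smooth path of Cauchy hypersurfaces. The Gauss images along the path are embedded by (1) and integrable. By (2) and the previous paragraph, they lie in one orbit $\mathcal O$.

Now let $L\in\mathcal L$. Choose Lagrangian embeddings $\iota_s:\Sigma\to T^*\Sigma$, for $s\in[0,1]$, from the zero section to $L$. The map $\vartheta(TL):L\to\mathbb R/\pi\mathbb Z$ is null-homotopic, since it is so for the zero section. By (4), $[\eta_L]=-n[\lambda|_L]$. Hence $\eta_L$ is exact if and only if $L$ is integrable.

Hamiltonian isotopies preserve exactness of $\lambda|_L$, so the elements of $\mathcal O$ are integrable.

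Conversely, suppose $\lambda|_L$ is exact. Let $a_s$ be the harmonic $1$-form on $\Sigma$ representing $[\iota_s^*\lambda]$, so that $a_0=a_1=0$. Compose $\iota_s$ with the fibrewise translation by $-a_s$. The projection of $\iota_s$ to $\Sigma$ is homotopic to the identity, so the new embeddings pull $\lambda$ back to exact forms. The endpoints are unchanged. Thus $L\in\mathcal O$. ∎

## 4. Proof of Theorem B(2)

Comparing indices with Lagrangian angles at intersection points is the idea of the Thomas–Yau uniqueness theorem [TY]. See [Im] for a Kähler–Einstein version and [Li] for a quantitative Calabi–Yau version. We carry it out with generating functions.

By [Si] (see also [Vi]), each $L\in\mathcal O$ has a generating function $F:\Sigma\times\mathbb R^k\to\mathbb R$ with the following properties:

- Outside a compact set, $F(x,\xi)$ is a nondegenerate quadratic form in $\xi$, of some index $d$.
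- The set $C=\{\partial_\xi F=0\}$ is cut out transversally.
- The map $(x,\xi)\mapsto(x,\partial_xF)$ is a diffeomorphism $C\to L$.

In particular $d(F|_C)=\lambda|_L$. For large $R$,
$$H_{*+d}(\{F\le R\},\{F\le-R\};\mathbb Z/2)\cong H_*(\Sigma;\mathbb Z/2).$$
Let $c_-$ and $c_+$ be the minimax values of the nonzero classes of degrees $d$ and $d+n$. Viterbo [Vi] proved that
$$\gamma(L,\Lambda_\Sigma):=c_+-c_-$$
is independent of $F$, is nonnegative, and vanishes only when $L$ is the zero section.

Write $\operatorname{ind}_-$ and $\operatorname{ind}_+$ for the numbers of negative and positive eigenvalues. There are critical points $z_\pm=(x_\pm,\xi_\pm)$ of $F$ with
$$F(z_\pm)=c_\pm,\qquad \operatorname{ind}_-\operatorname{Hess}F(z_-)\le d,\qquad \operatorname{ind}_+\operatorname{Hess}F(z_+)\le k-d.\tag{5}$$
Indeed, for a Morse function the minimax value of a class of degree $j$ is attained at a critical point of index $j$. In general, approximate $F$ in $C^2$ by Morse functions equal to $F$ outside a fixed compact set, and pass to the limit.

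Let $E$ be an invertible complex symmetric matrix with $\operatorname{Re}E\ge0$. Its eigenvalues lie in the closed right half-plane. Let $\operatorname{Arg}E$ be the sum of their arguments, each taken in $[-\pi/2,\pi/2]$. On the set of such matrices, this is a continuous determination of $\arg\det E$.

**Lemma 4.1.** *Let $B$ and $\mathcal H$ be real symmetric matrices of sizes $n$ and $n+k$. If $E=((1+iB)\oplus0)+i\mathcal H$ is invertible, then*
$$\frac{\pi k}2-\pi\operatorname{ind}_-\mathcal H\ \le\ \operatorname{Arg}E-\operatorname{tr}\arctan B\ \le\ -\frac{\pi k}2+\pi\operatorname{ind}_+\mathcal H .$$

*Proof.* The second inequality follows from the first by complex conjugation.

For the first, adding a small positive multiple of the identity to $\mathcal H$ does not increase $\operatorname{ind}_-$. By continuity we may therefore assume that the lower $k\times k$ block $\mathcal H_2$ is invertible.

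Completing the square is a unipotent congruence. It fixes $(1+iB)\oplus0$ and turns $\mathcal H$ into $\mathcal H_1\oplus\mathcal H_2$. It preserves $\operatorname{Arg}$, since it is joined to the identity through congruences of determinant one. Therefore
$$\operatorname{Arg}E=\operatorname{tr}\arctan(B+\mathcal H_1)+\frac{\pi k}2-\pi\operatorname{ind}_-\mathcal H_2 .$$
Put $m=\operatorname{ind}_-\mathcal H_1$. With eigenvalues in decreasing order, Weyl's inequalities give $\lambda_j(B+\mathcal H_1)\ge\lambda_{j+m}(B)$ for $j\le n-m$. Any two values of $\arctan$ differ by less than $\pi$. Hence
$$\operatorname{tr}\arctan(B+\mathcal H_1)\ge\operatorname{tr}\arctan B-\pi m.$$
Finally, $m+\operatorname{ind}_-\mathcal H_2=\operatorname{ind}_-\mathcal H$. ∎

On $C$, put $E=(G\oplus0)+i\operatorname{Hess}F$. Here $G$ is given by (3), and the Hessian is taken for the product metric.

The space $TC$ is the kernel of the surjective map formed by the last $k$ rows of $\operatorname{Hess}F$. On $TC$, the map $E$ is $(G\dot x+i\dot p,\,0)$. In a real basis of the domain adapted to $TC$, the matrix of $E$ is therefore block triangular. One diagonal block is the matrix in (3). The other is $i$ times an invertible real matrix of size $k$.

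So $E$ is invertible, and $\operatorname{Arg}E\equiv\vartheta(TL)+\pi k/2$ modulo $\pi$. By (4) we may take
$$\Theta_L=\operatorname{Arg}E-\frac{\pi k}2+\pi d-nF .$$
At $z_\pm$ we have $p=0$ and $G=1+iB$. Lemma 4.1 and (5) give
$$\Theta_L(z_-)\ge\Theta_\Sigma(x_-)-nc_-,\qquad \Theta_L(z_+)\le\Theta_\Sigma(x_+)-nc_+ .$$
Subtracting proves the inequality. ∎

## 5. Proof of Theorem A

Let $n=3$. For $s\in[0,1]$ consider the equation
$$\sum_{j=1}^3f_s(\kappa_j)=0,\qquad f_s(\kappa)=\int_0^\kappa\frac{dr}{1+sr^2}.\tag{$*_s$}$$
For $s=0$ this is the maximal hypersurface equation. For $s=1$ it is $\Theta_\Sigma=0$. The left side equals $\int_0^1\operatorname{tr}\big(B(1+sr^2B^2)^{-1}\big)\,dr$, so it is smooth in $(s,B)$.

We use the continuity method in $s$. The key point is that, for $0<s<1$, the value $\max\kappa_j^2$ cannot lie in the nonempty interval $(2+s,\,3/s]$.

### 5.1. The curvature gap

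**Proposition 5.1.** *Let $s\in[0,1]$, and let $\Sigma$ be a Cauchy hypersurface solving $(*_s)$. If $s\kappa_j^2\le3$ everywhere for all $j$, then $\kappa_j^2\le2+s$ everywhere for all $j$.*

For $s=0$ this says that the Ricci curvature is nonpositive, a theorem of Moriani and Trebeschi [MT].

*Proof.* Reversing the time orientation replaces $B$ by $-B$ and preserves $(*_s)$. So it suffices to bound the maximum $\kappa$ of the largest principal curvature. We may assume $\kappa>0$.

Work at a point where this maximum is attained. Choose an orthonormal frame diagonalizing $h=g(B\cdot,\cdot)$, with $\kappa=\kappa_1\ge\kappa_2\ge\kappa_3$. The multiplicity $m$ of $\kappa$ is $1$ or $2$, by $(*_s)$. Write $h_{ijk}=\nabla_kh_{ij}$ and $h_{ijkl}=\nabla_l\nabla_kh_{ij}$. By the Codazzi equation, $h_{ijk}$ is totally symmetric. Put
$$w_j=\frac1{1+s\kappa_j^2},\qquad a=\kappa_2,\qquad b=\kappa_3.$$
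The addition formulas for tangent and cosine, applied to $(*_s)$, give
$$a+b=-\kappa(1-sab),\qquad 1-sab>0.\tag{6}$$

*Step 1: the maximum principle.* The tensor $P=\kappa g-h$, with $\kappa$ constant, is nonnegative on $\Sigma$. Its first derivatives therefore vanish on its kernel at our point. Thus $h_{ijk}=0$ for $i,j\le m$. In particular, $h_{1jk}=0$ unless $j,k>m$.

Fix $k$, and transport the frame in parallel along the geodesic with parameter $r$ and initial velocity $e_k$. Evaluate $P$ on the vector
$$e_1+r\sum_{j>m}\frac{h_{1jk}}{\kappa-\kappa_j}\,e_j,$$
with coefficients frozen at $r=0$. The result is nonnegative and vanishes at $r=0$. Its second derivative there gives (cf. [BCD])
$$h_{11kk}+2\sum_{j>m}\frac{h_{1jk}^2}{\kappa-\kappa_j}\le0.\tag{7}$$

By the Gauss equation, the sectional curvature of $e_1\wedge e_k$ is $-1-\kappa\kappa_k$. The Codazzi equation and the Ricci identity give
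$$h_{11kk}=h_{kk11}-(\kappa-\kappa_k)(1+\kappa\kappa_k).\tag{8}$$

The differential of $\operatorname{tr}f_s(B)$ is $\operatorname{tr}\big((1+sB^2)^{-1}dB\big)$. Differentiating $(*_s)$ once and twice in the direction $e_1$ gives
$$w_2h_{122}+w_3h_{133}=0,\qquad \sum_kw_kh_{kk11}=s\sum_{j,k}(\kappa_j+\kappa_k)w_jw_kh_{1jk}^2.\tag{9}$$

For $j>m$ put $c_j=(1+s\kappa\kappa_j)/(\kappa-\kappa_j)$, so that $s\kappa_jw_j+(\kappa-\kappa_j)^{-1}=c_jw_j$. Multiply (7) by $w_k$, sum over $k$, and use (8) and (9). This gives
$$\sum_{k=2}^3w_k(\kappa-\kappa_k)(1+\kappa\kappa_k)\ \ge\ 2\sum_{j,k>m}c_jw_jw_kh_{1jk}^2.\tag{10}$$

*Step 2: the right side of (10) is nonnegative.* If $m=2$, then $h_{122}=0$. By (9), $h_{133}=0$, and the right side vanishes.

If $m=1$, then by (9) the right side equals
$$2(c_2+c_3)\big(w_2^2h_{122}^2+w_2w_3h_{123}^2\big).$$
By (6) and the hypothesis,
$$c_2+c_3=\frac{\kappa(1-sab)(3-s\kappa^2)}{(\kappa-a)(\kappa-b)}\ge0 .$$

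*Step 3: algebra.* Clearing denominators in the left side of (10), we obtain
$$N(a,b):=(\kappa-a)(1+\kappa a)(1+sb^2)+(\kappa-b)(1+\kappa b)(1+sa^2)\ge0 .$$
With $z=ab$, expansion gives
$$N=2\kappa+(\kappa^2-1)(1+sz)(a+b)-(1-s)\kappa\big((a+b)^2-2z\big)-2s\kappa z^2 .$$
For any pair with $a+b=-\kappa(1-sz)$, this factors as
$$N=\kappa(1-sz)R(z),\qquad R(z)=3-(2-s)\kappa^2+(2+s-s^2\kappa^2)z.\tag{11}$$
Hence $R(ab)\ge0$. The function $R$ is nondecreasing, because $2+s-s^2\kappa^2\ge2-2s\ge0$.

Let $t$ be the positive solution of $2t=\kappa(1-st^2)$. If $ab>0$, then (6) gives $2\sqrt{ab}\le\kappa(1-sab)$, so $\sqrt{ab}\le t$. In all cases $ab\le t^2$, and therefore $R(t^2)\ge0$.

The pair $(-t,-t)$ satisfies the constraint in (11), so
$$2(\kappa+t)(1-\kappa t)(1+st^2)=N(-t,-t)=2t\,R(t^2)\ge0 .$$
Thus $\kappa t\le1$. Multiplying the equation for $t$ by $\kappa$ gives
$$\kappa^2=2\kappa t+s(\kappa t)^2\le2+s.\qquad∎$$

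### 5.2. Compactness

We use two published results.

- **[ABBZ]** There is a time function $T:M\to\mathbb R$, onto $\mathbb R$, whose level sets $\{T=c\}$ are Cauchy hypersurfaces with $\operatorname{tr}B=-3c$.
- **[Yu]** A smooth solution of $\operatorname{tr}\arctan D^2w=c$ on the unit ball of $\mathbb R^3$ satisfies an interior Hölder estimate for $D^2w$ in terms of $\|D^2w\|_\infty$.

Apply the second result to $r^{-2}w(r\,\cdot)$ and let $r\to\infty$. It follows that an entire solution on $\mathbb R^3$ with bounded Hessian is a quadratic polynomial.

Fix a Cauchy temporal function $\tau$. It splits $M=\mathbb R\times\Sigma_0$, with metric $-\beta\,d\tau^2+g_\tau$. The Cauchy hypersurfaces are the spacelike graphs of functions $u$ on the closed manifold $\Sigma_0$.

**Proposition 5.2.** *Let $s_j\in[0,1]$ and let $\Sigma_j$ be Cauchy hypersurfaces solving $(*_{s_j})$, with principal curvatures in $[-\sqrt3,\sqrt3]$. Then a subsequence converges smoothly to a Cauchy hypersurface.*

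*Proof.* Assume $s_j\to s$. We drop the index $j$ in the first two estimates.

*Height.* At a maximum point of $T|_\Sigma$, the hypersurface touches a level set of $T$ from the past. So $\operatorname{tr}B\le-3\max_\Sigma T$ there, and $\max_\Sigma T\le\sqrt3$. The minimum is treated in the same way. Hence $\Sigma$ lies in the compact set $\{|T|\le\sqrt3\}$.

*Gradient.* Regard $u=\tau|_\Sigma$ as a function on $\Sigma$ with its induced metric. Then
$$|\nabla u|^2=\nu(\tau)^2-\beta^{-1},\qquad \operatorname{Hess}_\Sigma u=\operatorname{Hess}_M\tau|_{T\Sigma}+\nu(\tau)\,h .$$
A unit tangent vector $e$ has squared length $1+2\beta\,e(u)^2$ in the Riemannian metric $\beta\,d\tau^2+g_\tau$. It follows that
$$|\operatorname{Hess}_\Sigma u|\le C_0(1+|\nabla u|^2)$$
for a uniform $C_0>0$. At a positive maximum of $e^{4C_0u}|\nabla u|^2$, differentiating along $\nabla u$ gives
$$4C_0|\nabla u|^4=-2\operatorname{Hess}_\Sigma u(\nabla u,\nabla u).$$
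So $|\nabla u|\le1$ at that point. Since $u$ is bounded, $|\nabla u|$ is uniformly bounded. Equivalently, the graphs are uniformly spacelike.

*Second derivatives.* In coordinates, $h=A\,D^2u+A'$. The scalar $A>0$, the matrix $A'$ and the induced metric are smooth functions of $(x,u,Du)$. So the $u_j$ are bounded in $C^2$. They solve equations
$$\mathcal F(s_j,x,u_j,Du_j,D^2u_j)=0,$$
where $\mathcal F$ is smooth and uniformly elliptic on the relevant compact set.

*Third derivatives.* Use finitely many charts, with compact subsets that still cover $\Sigma_0$. Suppose the maximum $m_j$ of $|D^3u_j|$ over these subsets tends to infinity, and is attained at $x_j$. Define
$$v_j(z)=m_j^2\Big(u_j(x_j+z/m_j)-u_j(x_j)-Du_j(x_j)\,z/m_j\Big).$$
On balls exhausting $\mathbb R^3$, both $D^2v_j$ and $D^3v_j$ are uniformly bounded, and $|D^3v_j(0)|=1$.

Differentiate the equation once. Each first derivative of $v_j$ then solves a uniformly elliptic linear equation whose coefficients and right side are uniformly bounded and Lipschitz in $z$. By the Schauder estimates, a subsequence of $v_j$ converges in $C^3_{\mathrm{loc}}$ to a function $v$ with bounded Hessian and $|D^3v(0)|=1$.

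In the limiting equation, the arguments $(x,u,Du)$ are constant. After a linear change of variables and the addition of a quadratic polynomial, $v$ becomes an entire solution $w$ of $\operatorname{tr}f_s(D^2w)=0$. It is smooth by elliptic regularity and has bounded Hessian.

If $s=0$, then $w$ is harmonic, hence quadratic. If $s>0$, then $\operatorname{tr}\arctan D^2(\sqrt s\,w)=0$, and $w$ is quadratic by [Yu]. Both cases contradict $D^3v(0)\neq0$.

So the $u_j$ are bounded in $C^3$. The Schauder estimates then bound all higher derivatives. ∎

### 5.3. Conclusion

Let $I$ be the set of $s\in[0,1]$ for which some Cauchy hypersurface solves $(*_s)$ with all $\kappa_j^2\le2+s$. The maximal hypersurface $\{T=0\}$ and Proposition 5.1 show that $0\in I$. Proposition 5.2 shows that $I$ is closed.

Let $s\in I$ with $s<1$. Under a variation with velocity $\zeta\nu$, the shape operator varies by $\nabla^2\zeta-\zeta(1+B^2)$. Tangential variations contribute nothing at a solution. So the linearization of $(*_s)$ is
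$$\zeta\longmapsto\sum_j\frac{\zeta_{jj}-(1+\kappa_j^2)\zeta}{1+s\kappa_j^2}.$$
This operator is elliptic with negative zeroth-order coefficient. It is therefore an isomorphism $C^{2,1/2}\to C^{0,1/2}$.

For $s'\in[0,1]$ near $s$, the implicit function theorem gives solutions of $(*_{s'})$ that are $C^2$-close to the given one. They are smooth by elliptic regularity. Since $s(2+s)<3$, they satisfy $s'\kappa_j^2<3$. Proposition 5.1 then gives $s'\in I$.

Thus $I$ contains $[0,1)$. Being closed, it contains $1$. We obtain a Cauchy hypersurface $\Sigma_*$ with $\Theta_{\Sigma_*}=0$ and $|\kappa_j|\le\sqrt3$. By (4), $\Lambda_{ML}:=\Lambda_{\Sigma_*}$ is minimal.

If $L\in\mathcal L$ is minimal, then $\eta_L=0$, so $L\in\mathcal O$ by Theorem B(1). Theorem B(2) gives $\gamma(L,\Lambda_{ML})=0$, so $L=\Lambda_{ML}$. The assertions about the orbit follow from Theorem B(1).

For optimality, write $\mathbb R^{3,2}=\mathbb R^{1,1}\oplus\mathbb R^{2,1}$. Let $M$ be the quotient of
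$$\{(x\sin t,\ x'\cos t):x\in\mathbb H^1,\ x'\in\mathbb H^2,\ 0<t<\pi/2\}$$
by $\mathbb Z\times\pi_1S$. The level sets of $t$ have principal curvatures $\cot t,-\tan t,-\tan t$, so $\Theta=\pi/2-3t$. Their common Gauss image is minimal. By uniqueness, every solution of $\Theta=0$ has this Gauss image and is therefore a level set. It must be $t=\pi/6$, where $\cot t=\sqrt3$. ∎

## 6. Realizable Lagrangians

Let $L\in\mathcal O$. By Theorem B(1), $\widetilde L$ has an equivariant horizontal lift $(y,v)$ to $U$. Since $\widetilde L$ is connected, its horizontal lifts are exactly the maps $\phi_t(y,v)$ with $t$ constant.

Let $\mathcal A(L)\subset\mathbb R/\pi\mathbb Z$ be the set of all angles at all points of this lift. It is well defined up to translation.

**Lemma 6.1.** *$L\in\mathcal O$ is realizable if and only if $\mathcal A(L)\ne\mathbb R/\pi\mathbb Z$.*

*Proof.* A realization together with its normal is a horizontal lift, so it is one of the maps $y_t$. By Lemma 2.1(b), $y_t$ is an immersion exactly when $t+\pi/2\notin\mathcal A(L)$. In that case it is spacelike and equivariant. It is complete because $L$ is compact, so it is an embedding by Lemma 2.2. ∎

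**Lemma 6.2.** *Let $\iota_s:N\to X_\Gamma$ be a path of Lagrangian embeddings of a closed connected manifold, with $\iota_s^*\big(\omega(\partial_s\iota_s,\cdot)\big)=dK_s$. Suppose $o,o'\in N$ satisfy:*

- *$\iota_s$ is independent of $s$ at $o$ and near $o'$, and $K_s(o)=K_s(o')$;*
- *the planes $d\iota_s(T_oN)$ form a loop of Maslov index $m$.*

*Then, for any path $c$ from $o'$ to $o$, the integral $\int_c\eta$ changes by $\pm\pi m$ from the first embedding to the last.*

*Proof.* We have $\partial_s\iota_s^*\lambda=d\big(K_s+\lambda(\partial_s\iota_s)\big)$, so $\int_c\iota_s^*\lambda$ is constant.

The integral $\int_cd\vartheta$ changes by the net change of $\vartheta$ at $o$ minus that at $o'$. The latter is zero. The former is $\pm\pi m$, because $e^{2i\vartheta}$ is the squared determinant that defines the Maslov index. Now apply (4). ∎

### Proof of Theorem C

(1) If $L$ is realizable, Lemma 2.1 shows that $\sum\arctan\kappa_j$ is a primitive of $\eta_L$. It takes values in $(-n\pi/2,n\pi/2)$, so $\operatorname{osc}\Theta_L<n\pi$. The same bound holds for $\Theta_\Sigma$, which is constant when $\Lambda_\Sigma$ is minimal. Theorem B(2) gives both bounds on $\gamma$.

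For any $f\in C^\infty(\Sigma)$, the graph of $df$ belongs to $\mathcal O$ and has $\gamma=\operatorname{osc}f$. So $\gamma$ is unbounded on $\mathcal O$.

(2) In the given open set, take a small Darboux ball centred at a point $o\in L$, with coordinates $(a_j,b_j)$. Choose $o'\in L$ outside its closure. Let $K$ be supported in the ball and equal to $(a_1^2+b_1^2)/2$ near $o$.

The flow of $K$ fixes $o$ and rotates the first coordinate plane there. In time $2\pi r$, with $r\in\mathbb N$, it moves $T_oL$ around a loop of Maslov index $\pm2r$. Also $K(o)=K(o')=0$. By Lemma 6.2, $\Theta_L(o)-\Theta_L(o')$ changes by $\pm2\pi r$. For large $r$, the image of $L$ violates the bound in (1). ∎

### Proof of Theorem D

For $n=2$, the map $X_\Gamma\to S\times S$ is a covering. Up to constant factors, it preserves the metric and pulls back the difference of the two area forms to $\omega$. These constants do not affect $\eta$, except possibly for its sign, and the criterion is invariant under $\Theta\mapsto-\Theta$.

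The graph of the equivariant lift $\widetilde\varphi$ defines $L_\varphi\subset X_\Gamma$, which maps diffeomorphically onto the graph of $\varphi$. By Moser's theorem, $\varphi$ is isotopic to $\varphi_{ML}$ through area-preserving maps. So $L_\varphi\in\mathcal L$.

We first check that the graph of $\varphi$ is a Gauss image in the sense of [BS] exactly when $L_\varphi$ is realizable. A realization projects to a $\rho$-equivariant spacelike immersion into $\mathrm{PSL}_2\mathbb R=\mathbb H^{2,1}/\{\pm1\}$, which is an embedding by [Me, Lemma 6].

Conversely, a $\rho$-equivariant spacelike embedding lifts equivariantly for the standard lift [BS, Lemma 2.1]. Suppose its Gauss image projects onto the graph of $\varphi$. Then it is the graph of $\rho_r(\delta)\circ\widetilde\varphi$ for some $\delta\in\Gamma$. Invariance under $\Gamma$ forces $\delta$ to be central, hence trivial. So $L_\varphi$ is realizable.

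(1) Exactness of $\eta$ is necessary by Lemma 2.1. Assume $\eta=d\Theta$. Then $L_\varphi\in\mathcal O$, and we compute $\mathcal A(L_\varphi)$.

We use the following formula of [KS]. For a spacelike surface with induced metric $g$ and rotation $j$ by $\pi/2$, the two components of the Gauss map pull back the hyperbolic metric to
$$g\big((1\pm jB)\,\cdot\,,(1\pm jB)\,\cdot\big).$$
Apply this near a given point to an immersed $y_t$. Since $L_\varphi$ is the graph of a diffeomorphism, $\det(1\pm jB)=1+\kappa_1\kappa_2\ne0$. By Lemma 2.1(b), this means $\theta_1-\theta_2\not\equiv\pi/2$ modulo $\pi$.

The angles can therefore be written uniquely as $m\pm b$, with continuous functions $m:S\to\mathbb R/\pi\mathbb Z$ and $b:S\to[0,\pi/4)$. By Lemma 2.1(a) and continuity, $m\equiv\Theta/2+\text{const}$.

At a point $x$, choose $t=m(x)$. Then $B=\operatorname{diag}(k,-k)$ at $x$, with $k=\tan b(x)$. The operator $jB$ is symmetric with eigenvalues $\pm k$. So the singular values of $d\varphi$ are $\big(\frac{1+k}{1-k}\big)^{\pm1}$, and
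$$|\mu|=\frac{2k}{1+k^2}=\sin2b .$$

The function $b$ vanishes somewhere. Otherwise the directions of maximal stretching would form a line field on $S$, which is impossible since $\chi(S)\neq0$. Hence the ranges of $\Theta/2+b$ and $\Theta/2-b$ are intersecting intervals.

Up to translation, $\mathcal A(L_\varphi)$ is therefore the image in $\mathbb R/\pi\mathbb Z$ of
$$\Big[\tfrac12\min(\Theta-\arcsin|\mu|),\ \tfrac12\max(\Theta+\arcsin|\mu|)\Big].$$
This image is a proper subset exactly when the interval has length less than $\pi$. Lemma 6.1 proves (1).

(2) Choose $K$ supported in the disc and equal to $(a_1^2+b_1^2)/2$ in Darboux coordinates $(a_1,b_1)$ near a point $o$. Let $\psi_s$, for $0\le s\le2\pi$, be its flow. Choose $o'$ outside the support of $K$.

Lift the embeddings $x\mapsto(x,\varphi_{ML}\psi_s(x))$ to $X_\Gamma$. They satisfy the hypotheses of Lemma 6.2, with $K_s$ a constant multiple of $K$. The differential of $\psi_s$ at $o$ makes one full rotation, so the Maslov index is $\pm2$.

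At $s=0$ we have $\eta=0$. For $\psi=\psi_{2\pi}$, the graph of $\varphi_{ML}\circ\psi$ therefore has $\int_c\eta=\pm2\pi$. Any primitive of $\eta$ has oscillation at least $2\pi$, so the criterion in (1) fails.

Finally, this graph is the image of $\Lambda_{ML}$ under $\psi^{-1}\times\mathrm{id}$, which is a Hamiltonian diffeomorphism of $S\times S$. ∎

## References

- [ABBZ] L. Andersson, T. Barbot, F. Béguin, A. Zeghib, *Cosmological time versus CMC time in spacetimes of constant curvature*, Asian J. Math. 16 (2012). The anti-de Sitter case is in arXiv:math/0701452.
- [BCD] S. Brendle, K. Choi, P. Daskalopoulos, *Asymptotic behavior of flows by powers of the Gaussian curvature*, Acta Math. 219 (2017).
- [BeS] A. Bernal, M. Sánchez, *Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions*, Lett. Math. Phys. 77 (2006).
- [BS] F. Bonsante, A. Seppi, *Equivariant maps into Anti-de Sitter space and the symplectic geometry of $\mathbb H^2\times\mathbb H^2$*, arXiv:1706.00846.
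- [ES] C. El Emam, A. Seppi, *On the Gauss map of equivariant immersions in hyperbolic space*, arXiv:2008.07390.
- [Im] Y. Imagi, *Generalized Thomas–Yau uniqueness theorems*, arXiv:2012.14647.
- [KS] K. Krasnov, J.-M. Schlenker, *Minimal surfaces and particles in 3-manifolds*, Geom. Dedicata 126 (2007).
- [La] F. Labourie, *Surfaces convexes dans l'espace hyperbolique et $\mathbb{CP}^1$-structures*, J. London Math. Soc. 45 (1992).
- [Li] Y. Li, *Quantitative Thomas–Yau uniqueness*, arXiv:2207.08047.
- [Me] G. Mess, *Lorentz spacetimes of constant curvature*, Geom. Dedicata 126 (2007).
- [MT] A. Moriani, E. Trebeschi, *On the scalar curvature of complete maximal spacelike submanifolds in pseudo-hyperbolic spaces*, arXiv:2411.10352.
- [Sc] R. Schoen, *The role of harmonic mappings in rigidity and deformation problems*, in Complex Geometry (Osaka, 1990), Dekker, 1993.
- [Se] A. Seppi, *The flux homomorphism on closed hyperbolic surfaces and Anti-de Sitter three-dimensional geometry*, arXiv:1712.02413.
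- [Si] J.-C. Sikorav, *Problèmes d'intersections et de points fixes en géométrie hamiltonienne*, Comment. Math. Helv. 62 (1987).
- [Sm] K. Smoczyk, *Evolution of spacelike surfaces in anti-De Sitter space by their Lagrangian angle*, arXiv:1107.1836.
- [TY] R. Thomas, S.-T. Yau, *Special Lagrangians, stable bundles and mean curvature flow*, Comm. Anal. Geom. 10 (2002).
- [Vi] C. Viterbo, *Symplectic topology as the geometry of generating functions*, Math. Ann. 292 (1992).
- [VW] J. Van der Veken, A. Wijffels, *Lagrangian submanifolds of the complex hyperbolic quadric*, arXiv:2002.10314.
- [Yu] Y. Yuan, *A priori estimates for solutions of fully nonlinear special Lagrangian equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 18 (2001), 261–270.
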